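\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\e}{\mathrm{e}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ImH}{\operatorname{Im}\HH}

\title{\bf $K3$-stabilisation and the limit\\ of monopole methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}\noindent
The Bauer--Furuta invariants of $K3$ and of $S^2\!\times\!S^2$ are a
hyperk\"ahler moment map and the Euler class of the adjoint
representation. Both maps make sense for every compact gauge group. It
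is shown that, whenever the moment map is proper, its $n$-th power is
stably divisible by the $(n-o(n))$-th power of the Euler class.
Consequently, localisation with respect to $K3$ agrees with
localisation with respect to $S^2\!\times\!S^2$, and the stable maps
which Furuta's method has to exclude exist up to a sublinear distance
from the $10/8$-line. No single monopole equation of this kind, abelian
or not, can improve the slope $10/8$ by that method. The proof rests on
a quantitative nilpotence theorem for compact Lie groups.
\end{abstract}

\section*{Introduction}

Let $X$ be a closed smooth spin 4-manifold with $b_1(X)=0$. Write its
signature as $-16k$, with $k\geqslant1$, and let $b=b^+(X)$. The
$11/8$-conjecture predicts that $b\geqslant3k$, with equality for the
connected sums of $K3$ surfaces. Furuta~\cite{Furuta} proved that
$b\geqslant2k+1$. His argument has two halves. Analysis turns the
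monopole equations on $X$ into a $\mathrm{Pin}(2)$-equivariant stable
map between representation spheres, and topology shows that there is no
such map when $b$ is small.

For the classical equations, the second half has been exhausted.
Following work of Stolz~\cite{Stolz} and others, Hopkins, Lin, Shi, and
Xu~\cite{HLSX} found the least $b$ for which such a map exists: it lies
between $2k+2$ and $2k+4$ for $k\geqslant2$. Liu and Qin~\cite{LiuQin}
have recently improved the resulting bound on $b^+(X)$ by one for
$k\equiv4\pmod 8$, using the simple type theorem of He, Li, and
Wang~\cite{HLW}. The slope has not moved. It is therefore natural to
change the equations. There is a monopole equation for every
quaternionic representation of every compact Lie group, and each poses
its own problem in equivariant homotopy theory. A count of dimensions
leaves room for any slope up to $11/8$. The purpose of this article is
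to show that none of these problems has a slope better than $10/8$.

The way there leads through the stable Bauer--Furuta invariants of
Szymik~\cite{Szymik}. He inverted the invariant $\eta$ of $K3$ and the
invariant $\e(D)$ of $S^2\!\times\!S^2$, and compared the two
localisations by showing that $\eta$ divides a power of $\e(D)$. He
also observed that an $S^2\!\times\!S^2$ summand in a connected sum of
$K3$ surfaces would refute the $11/8$-conjecture. We will see that, as
far as stable homotopy theory can tell, a sum of $n$ such surfaces has
$n-o(n)$ of these summands, whatever the gauge group may be. This is
Theorem~\ref{thm:main}. It implies that the two localisations coincide,
see Corollary~\ref{cor:localisation}, and it produces the maps near the
$10/8$-line, see Theorem~\ref{thm:FM}. The rate is optimal.

Let me say plainly what is not proved here. These are theorems about
the reach of a method. They settle neither the $11/8$-conjecture nor
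Bauer's question, recalled in~\cite{Szymik}, whether homotopy
equivalent simply-connected 4-manifolds are $K3$-stably diffeomorphic.
I do not construct Bauer--Furuta invariants for non-abelian gauge
groups, where bubbling is in the way. The results say that a
construction with the expected source and target would not improve the
slope. Finally, the error term depends on the group, so that arguments
in which the group grows with $k$ are not excluded.

The first two sections set up the problem. Section~\ref{sec:twistor}
solves it in complex cobordism, using the circle which rotates the
complex structures of a hyperk\"ahler manifold.
Sections~\ref{sec:powers} and~\ref{sec:orbits} descend from complex
cobordism to stable homotopy with a sublinear loss. This step works for
every map of finite equivariant complexes, see
Theorem~\ref{thm:criterion} and Corollary~\ref{cor:rate}. The last two
sections contain the main results and examples.

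That \emph{some} power of the moment map is divisible by the Euler
class can be deduced from the equivariant form~\cite{BGH} of the
nilpotence theorem~\cite{DHS}. In the classical case it amounts to the
nilpotence of the circle-equivariant invariants, see~\cite{FKM}. The
point here is the rate. The deep ingredient is the sublinear vanishing
curve of Hopkins and Smith, which is quoted as Theorem~\ref{thm:HS}. It
is brought to bear by the polynomial evaluation trick of Reed and
Solomon~\cite{ReedSolomon}.

\section{Monopole equations}\label{sec:equations}

Throughout, $\Gamma$ is a compact Lie group, and representations are
finite-dimensional and orthogonal. For a representation $W$, let
$S(W)$, $\DD(W)$, and $S^W$ be its unit sphere, its unit disk, and its
one-point compactification. The inclusion $\e(W)\colon S^0\to S^W$ is
its Euler class. Groups $[M,N]^\Gamma$ of stable maps refer to any
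universe which contains the representations under discussion.

A \emph{monopole datum} for $\Gamma$ consists of a quaternionic
representation $V$, with scalars acting from the right, a real
representation $W$, and a quadratic $\Gamma$-map
\[
  \mu\colon V\longrightarrow W\otimes\ImH=3W
\]
such that
\begin{equation}\label{eq:datum}
  \mu(vq)=\bar q\,\mu(v)\,q\quad\text{for }q\in\HH,
  \qquad\text{and}\qquad \mu^{-1}(0)=\{0\}.
\end{equation}
The second condition makes $\mu$ proper. It therefore extends to a map
$\mu\colon S^V\to S^{3W}$, and
\begin{equation}\label{eq:relation}
  \mu\,\e(V)=\e(W)^3.
\end{equation}

The examples arise as follows. Let $G$ be a closed normal subgroup of
$\Gamma$, the gauge group, and let $W$ be its Lie algebra. The quotient
$\Gamma/G$ records any further symmetries one wishes to use. Identify
$W$ with its dual, and let $\mu$ be the hyperk\"ahler moment map,
$\mu(v)(\xi)=\langle v,\xi v\rangle$. On a spin 4-manifold $X$ one then
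has the equations
\[
  D_A\phi=0,\qquad F_A^+=\mu(\phi)
\]
for a connection $A$ on the trivial $G$-bundle and a section $\phi$ of
the tensor product over $\HH$ of $V$ with the positive spinor bundle;
compare~\cite{Pidstrygach}. The condition $\mu^{-1}(0)=\{0\}$ is what
allows the Weitzenb\"ock formula to bound $\phi$. If $b_1(X)=0$, the
linearisation at the trivial solution has equivariant index $kV-bW$ in
Coulomb gauge.

Extending the terminology of~\cite{HLSX}, a \emph{Furuta--Mahowald
class of level} $(k,b)$ is a stable map
\[
  \beta\in[S^{kV},S^{bW}]^\Gamma
  \qquad\text{with}\qquad \beta\,\e(V)^k=\e(W)^b.
\]
By \emph{Furuta's method} I mean the following strategy: obtain such a
class from the equations on $X$, and then bound $b$ from below by
showing that there is none. By~\eqref{eq:relation}, the power $\mu^k$
is always a class of level $(k,3k)$.

In the classical case, $\Gamma$ is $\PP=\mathrm{Pin}(2)$, the gauge
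group is its identity component, $V=\HH$, and $W=D$ is the sign
representation. The moment map $v\mapsto\bar viv$ is the equivariant
Hopf map $\eta$. The Bauer--Furuta invariant $m(X)$ of~\cite{BF} is a
Furuta--Mahowald class, and
\[
  m(K3)=\eta,\qquad m(S^2\!\times\!S^2)=\e(D),
\]
see Section~8 of~\cite{Szymik}. Connected sums correspond to
products~\cite{Bauer}. This is the reason for regarding $\mu$ and
$\e(W)$ as the classes of $K3$ and $S^2\!\times\!S^2$ in general. No
analysis will be used in the proofs.

\section{Divisibility}\label{sec:divisibility}

A stable $\Gamma$-map $f\colon M\to N$ is \emph{divisible by}
$\e(W)^m$ if it is the product of $\e(W)^m$ with a stable map
$M\to S^{-mW}\wedge N$. In view of the cofibre sequence
$S(mW)_+\to S^0\to S^{mW}$, this happens if and only if the composite
\begin{equation}\label{eq:restriction}
  S(mW)_+\wedge M\longrightarrow M\stackrel{f}{\longrightarrow}N
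\end{equation}
is stably null.

We will compare this condition with a much weaker one. For a compact
Lie group $Q$, consider spectra with $Q$-action in the Borel sense,
that is, local systems of spectra on $\mathrm{B}Q$. Every based
$Q$-space gives one. Let $\MU$ be the complex cobordism spectrum, and
let $I$ be the fibre of the unit $\Sph\to\MU$, both with the trivial
action. A map $g\colon A\to B$ of spectra with $Q$-action will be
called \emph{$\MU$-null} if $\MU\wedge g$ is null as a map of spectra
with $Q$-action. Since $\MU$ is a ring spectrum, it is equivalent to
ask that the composite $A\to B\to\MU\wedge B$ be null, or that $g$ lift
to $I\wedge B$.

For $d\geqslant0$, let $h(d)$ be the least $s$ such that the map
$I^{\wedge s}\to\Sph$ of ordinary spectra factors through a
$d$-connected spectrum. As $I$ is $0$-connected, we have
$1\leqslant h(d)\leqslant d+1$. Much more is true.

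\begin{theorem}[Hopkins--Smith]\label{thm:HS}
  The quotient $h(d)/d$ tends to zero as $d$ tends to infinity.
\end{theorem}

This is the form of the nilpotence theorem which asserts a sublinear
vanishing curve in the Adams--Novikov spectral sequence, uniformly for
all connective spectra. See Section~3 of~\cite{Mathew} and Appendix~B
of~\cite{BHS}, and also~\cite{HPS}. It will enter through the next
observation.

\begin{proposition}\label{prop:free}
  Let $Z_s\to\dots\to Z_0$ be $\MU$-null maps of well-pointed
  $Q$-spaces, with $s=h(d)$, and let $t=d+2$. Let $K$ be a finite based
  $Q$-complex which is built from the base point by attaching free
  cells $Q\times\DD^l$ with $l\leqslant t+d$. Then every based $Q$-map
  $K\to\Sigma^tZ_s$ becomes equivariantly null-homotopic in
  $\Sigma^tZ_0$.
\end{proposition}

\begin{proof}
  Stably, each map $Z_{i+1}\to Z_i$ lifts to $I\wedge Z_i$. The
  composite therefore factors through $I^{\wedge s}\wedge Z_0$, and
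  hence through $J\wedge Z_0$ for a $d$-connected spectrum $J$. The
  spectrum $J\wedge\Sigma^tZ_0$ is $(t+d)$-connected, so every map into
  it from $K$ is null. As the cells of $K$ are free, this says that the
  $Q$-map
  \[
    K\longrightarrow\Sigma^tZ_0\longrightarrow
    \Omega^\infty\Sigma^\infty\Sigma^tZ_0
  \]
  is null-homotopic. By Freudenthal's theorem, the second arrow is
  $(2t-1)$-connected. Since $t+d=2t-2$, the null-homotopy can be lifted
  cell by cell.
\end{proof}

For a closed subgroup $H$ of $\Gamma$, let $Q(H)$ denote the quotient
of its normaliser by $H$. This group acts on all $H$-fixed point sets,
and the term `$\MU$-null' for a map between such sets will always refer
to this action.

\section{The twistor circle}\label{sec:twistor}

So far, the first condition in~\eqref{eq:datum} has played no part. It
reflects the rotations of the twistor sphere of a $K3$ surface. A
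circle of these rotations fixes one of the three imaginary directions,
and this is enough to split off one Euler class in complex cobordism.

\begin{proposition}\label{prop:twistor}
  For every monopole datum and every closed subgroup $H$ of $\Gamma$,
  the composite
  \[
    S(W^H)_+\wedge S^{V^H}\longrightarrow S^{V^H}
    \stackrel{\mu}{\longrightarrow}S^{3W^H}
  \]
  is $\MU$-null.
\end{proposition}

\begin{proof}
  The $H$-fixed points form a monopole datum for $Q(H)$, so we may
  assume that $H$ is trivial. Let $z\in\U(1)\subset\HH$ act on $V$ by
  $v\mapsto vz$, on $\ImH$ by $q\mapsto\bar zqz$, and trivially on $W$.
  By~\eqref{eq:datum}, the map $\mu$ is equivariant for
  $\Gamma'=\Gamma\times\U(1)$. Its target splits as $W\oplus W'$, where
  the first summand is $W\otimes\RR i$ and $W'=W\otimes j\CC$ is a
  complex representation of $\Gamma'$.

  For a based $\Gamma'$-space $P$, let $E^p(P)$ be the group of
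  homotopy classes of maps
  \[
    S(W)_+\wedge P\longrightarrow\Sigma^p\MU\wedge S^{W\oplus W'}
  \]
  of spectra with $\Gamma'$-action. The composite in the statement
  defines an element $u$ of $E^0(S^V)$, and it suffices to show that
  $u=0$. There is an exact sequence
  \begin{equation}\label{eq:gysin}
    E^{-1}(S^0)\longrightarrow E^{-1}(S(V)_+)\longrightarrow
    E^0(S^V)\longrightarrow E^0(S^0).
  \end{equation}
  The image of $u$ on the right vanishes, because $\mu(0)=0$ and the
  composite $S(W)_+\to S^0\to S^W$ is $\Gamma'$-equivariantly null. It
  remains to prove that the first map in~\eqref{eq:gysin} is onto.

  The representation $W\oplus W\oplus W'$ is complex. Up to a shift of
  degree, its Thom isomorphism identifies $E^*(P)$ with the reduced
  $\MU$-cohomology of the based Borel construction on
  $S(W)_+\wedge S^W\wedge P$. Put
  $Z=\mathrm{E}\Gamma\times_\Gamma S(W)$, and let $\xi$ be the vector
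  bundle over $Z$ which is associated with $W$. For $P=S^0$, the Borel
  construction is the Thom space of the pullback of $\xi$ to
  $Z\times\CC P^\infty$. Since $\U(1)$ acts on $V$ by complex scalars,
  for $P=S(V)_+$ it is equivalent to the Thom space of the pullback of
  $\xi$ to the complex projective bundle of $V$ over $Z$. By the
  projective bundle theorem, every class on the latter is a finite sum
  $\sum a_ix^i$, where $a_i\in\widetilde{\MU}{}^*(Z^\xi)$ and $x$ is
  the first Chern class of the tautological line bundle. That bundle is
  pulled back from $\CC P^\infty$. Hence the sum lies in the image of
  $E^*(S^0)$.
\end{proof}

In Borel complex cobordism we may therefore write $\mu=\e(W)y$ for some
class $y$. Then~\eqref{eq:relation} reads $\e(W)^3=\e(W)\,y\,\e(V)$,
and it follows by induction that $\e(V)^k$ divides $\e(W)^{2k+1}$.
Thus, a comparison of Euler classes in that theory can never give more
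than Furuta's inequality $b\geqslant2k+1$. The next two sections deal
with all other obstructions.

\section{Smash powers}\label{sec:powers}

Let $A\subset B$ be a closed equivariant cofibration of well-pointed
spaces. The $n$-th smash power of $B$ has a filtration
\[
  A^{\wedge n}=F_n\subset\dots\subset F_1\subset F_0=B^{\wedge n},
\]
in which $F_j$ consists of the base point and the points with at least
$j$ coordinates in $A$. This construction commutes with passage to
fixed points.

\begin{proposition}\label{prop:filtration}
  If the inclusion $A\to B$ of $Q$-spaces is $\MU$-null, then so are
  all the inclusions $F_{j+1}\to F_j$.
\end{proposition}

\begin{proof}
  For any $n$ maps $g_i\colon A_i\to B_i$ of spectra with $Q$-action,
  put
  \[
    F_j(g_1,\dots,g_n)=\operatorname*{hocolim}_{|T|\geqslant j}\;
    \bigwedge_{i\in T}A_i\wedge\bigwedge_{i\notin T}B_i,
  \]
  where the subsets $T$ of $\{1,\dots,n\}$ are ordered by reverse
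  inclusion. When each $g_i$ is the inclusion $g\colon A\to B$, this
  tower consists of the suspension spectra of the spaces $F_j$. The
  tower is additive in each of the arrows $g_i$, and smashing it with
  $\MU$ has the same effect as smashing any one of the arrows with
  $\MU$. By hypothesis, the arrow $\MU\wedge g$ is equivalent to
  $\MU\wedge0$. After smashing the tower with $\MU$, we may thus
  replace the $n$ copies of $g$ by zero, one after the other. It is
  then enough to show that the maps in the tower $F_j(0,\dots,0)$ are
  null.

  The zero arrow is the sum of the arrows $A\to0$ and $0\to B$. The
  first of these is $A$ smashed with $S^0\to[0,1]$, where the interval
  is based at $0$. The second is $B$ smashed with $*\to S^0$.
  Consequently, the tower is a sum of towers of the form
  \[
    A^{\wedge a}\wedge B^{\wedge(n-a)}\wedge C_j.
  \]
  Here $C_j$ is the $(a-j)$-skeleton of $[0,1]^{\wedge a}$ for
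  $j\leqslant a$, and a point for $j>a$. The group acts trivially on
  it. If $j\geqslant a$, the map $C_{j+1}\to C_j$ is null because its
  source is a point. If $j<a$, it is the inclusion of a skeleton of a
  contractible complex into the next skeleton, and this is null by
  cellular approximation.
\end{proof}

Now let $f\colon M\to N$ be a map of finite based $\Gamma$-complexes,
and let $W$ be a representation. Take $A=S(W)_+\wedge M$, and let $B$
be the reduced mapping cylinder of the composite
$\DD(W)_+\wedge M\to M\to N$. Then
\begin{equation}\label{eq:pair}
  A\;\subset\;\DD(W)_+\wedge M\;\subset\;B\;\simeq\;N,
\end{equation}
and we have the associated filtration of $F_0\simeq N^{\wedge n}$.

\begin{proposition}\label{prop:code}
  For $1\leqslant m\leqslant n$, the composite
  \[
    S(mW)_+\wedge M^{\wedge n}\longrightarrow M^{\wedge n}
    \stackrel{f^{\wedge n}}{\longrightarrow}N^{\wedge n}
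  \]
  factors equivariantly through $F_{n+1-m}$.
\end{proposition}

\begin{proof}
  View a point $w=(w_0,\dots,w_{m-1})$ of $S(mW)$ as the non-zero
  $W$-valued polynomial $p_w(x)=\sum w_ix^i$. It has at most $m-1$
  roots, so at least $n+1-m$ of the values $p_w(1),\dots,p_w(n)$ are
  non-zero. The $(n+1-m)$-th largest of their norms depends
  continuously on $w$, and is therefore bounded below by some
  $\delta>0$. Define $\rho\colon W\to\DD(W)$ by
  $\rho(v)=v/\max(\delta,|v|)$. The formula
  \[
    (w,x_1,\dots,x_n)\longmapsto
    \bigl(\rho(p_w(1)),x_1\bigr)\wedge\dots\wedge
    \bigl(\rho(p_w(n)),x_n\bigr)
  \]
  defines a $\Gamma$-map to $B^{\wedge n}$. At least $n+1-m$ of its
  coordinates lie in $A$, and its composite with the retraction onto
  $N^{\wedge n}$ is the given map.
\end{proof}

Each Euler class that we give up thus buys one further $\MU$-null map.
By Theorem~\ref{thm:HS}, we will only have to buy $o(n)$ of them.

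\section{Orbit types}\label{sec:orbits}

Keep $f\colon M\to N$ and $W$ as before. Let $\mathcal H$ be the set of
all finite intersections of isotropy groups of points of $M$ and of
$W$. It contains all isotropy groups of all the spaces
$S(mW)_+\wedge M^{\wedge n}$.

The set $\mathcal H$ consists of finitely many conjugacy classes.
Indeed, choose a representation $R$ which contains $W$ and a copy of
each of the finitely many orbit types of $M$. Every group in
$\mathcal H$ is the pointwise stabiliser of a linear subspace of $R$.
It is therefore an isotropy group in the sum of $\dim R$ copies of $R$,
and a representation has only finitely many orbit types.

Let $r$ be the number of these conjugacy classes, and let
$c=\dim M+\dim W$, where $\dim M$ is the topological dimension.

\begin{theorem}\label{thm:criterion}
  Suppose that the composite
  \[
    S(W^H)_+\wedge M^H\longrightarrow M^H
    \stackrel{f}{\longrightarrow}N^H
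  \]
  is $\MU$-null for every $H$ in $\mathcal H$. Then $f^{\wedge n}$ is
  stably divisible by $\e(W)^m$ whenever
  \[
    0\leqslant m\leqslant n+1-r\,h(cn).
  \]
\end{theorem}

\begin{proof}
  We may assume that $m\geqslant1$. Put $d=cn$, $s=h(d)$, and $t=d+2$.
  Then $m\leqslant n$ and $rs\leqslant n+1-m$. The space
  \[
    K=\Sigma^t\bigl(S(mW)_+\wedge M^{\wedge n}\bigr)
  \]
  has dimension at most $t+d$, and its isotropy groups lie in
  $\mathcal H$. It is a finite $\Gamma^{n+1}$-complex. By Illman's
  theorem on restriction to subgroups~\cite{Illman}, applied to the
  diagonal, we may replace it by an equivalent finite $\Gamma$-complex
  with the same two properties. Proposition~\ref{prop:code} gives a map
  \[
    \phi_0\colon K\longrightarrow\Sigma^tF_{rs},
  \]
  and by~\eqref{eq:restriction} it suffices to show that this becomes
  null in $\Sigma^tF_0$.

  Choose representatives $H_1,\dots,H_r$ of the conjugacy classes in
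  $\mathcal H$, ordered so that $H_i$ can be subconjugate to $H_l$ only
  if $l\leqslant i$. Let $K_i$ be the union of the base point and the
  cells of the types $H_1,\dots,H_i$. These are subcomplexes, with
  $K_0=*$ and $K_r=K$. We construct $\Gamma$-maps
  \[
    \phi_i\colon K\longrightarrow\Sigma^tF_{(r-i)s}
  \]
  such that $\phi_i$ is constant on $K_i$ and is homotopic to the image
  of $\phi_{i-1}$.

  Assume that $\phi_{i-1}$ has been found, and write $H=H_i$ and
  $Q=Q(H)$. The complex $L=K_i/K_{i-1}$ has only cells of type $H$
  apart from its base point. Hence $L\cong(\Gamma/H)_+\wedge_QL^H$, and
  $L^H$ is built from free cells $Q\times\DD^l$ with $l\leqslant t+d$.
  Therefore $\Gamma$-maps and $\Gamma$-homotopies from $L$ into any
  space correspond to $Q$-maps and $Q$-homotopies from $L^H$ into its
  $H$-fixed points.

  The hypothesis and~\eqref{eq:pair} say that $A^H\to B^H$ is
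  $\MU$-null. By Proposition~\ref{prop:filtration}, so is each of the
  $s$ inclusions
  \[
    F^H_{(r-i+1)s}\longrightarrow\dots\longrightarrow F^H_{(r-i)s}.
  \]
  Proposition~\ref{prop:free} now shows that the map on $L$ induced by
  $\phi_{i-1}$ becomes null in $\Sigma^tF_{(r-i)s}$. Pull the
  null-homotopy back to $K_i$ and extend it over $K$. Its end is the
  required map $\phi_i$. As $\phi_r$ is constant, this finishes the
  proof.
\end{proof}

The theorem determines the rate of divisibility of any map. Let
$\nu(f)$ be the supremum of the ratios $m/n$ for which $f^{\wedge n}$
is stably divisible by $\e(W)^m$. Let $\nu_H(f)$ be the supremum of the
ratios $m/n$ for which
\begin{equation}\label{eq:borelrate}
  S(mW^H)_+\wedge(M^H)^{\wedge n}\longrightarrow(N^H)^{\wedge n}
\end{equation}
is $\MU$-null. Both may be infinite.

\begin{corollary}\label{cor:rate}
  For every map $f$ of finite based $\Gamma$-complexes, we have
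  \[
    \nu(f)=\min_{H\in\mathcal H}\nu_H(f).
  \]
\end{corollary}

\begin{proof}
  A null-homotopy after suspension by a representation $R$ restricts to
  a null-homotopy on $H$-fixed points after suspension by $R^H$. As
  $S^{R^H}$ is invertible among spectra with $Q(H)$-action, this gives
  $\nu(f)\leqslant\nu_H(f)$.

  Conversely, the map~\eqref{eq:borelrate} is $\MU$-null precisely when
  $\e(W^H)^m$ divides $(f^H)^{\wedge n}$ in Borel complex cobordism.
  The pairs $(m,n)$ with this property are therefore closed under
  addition and under lowering $m$. Let $q$ be a positive rational
  number below the minimum. Since there are only finitely many
  conjugacy classes, there is one pair $(m_0,n_0)$ with $m_0/n_0=q$
  which works for all $H$ in $\mathcal H$. Apply
  Theorem~\ref{thm:criterion} to $f^{\wedge n_0}$ and $m_0W$, whose set
  of subgroups is contained in $\mathcal H$. Together with
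  Theorem~\ref{thm:HS}, it gives $\nu(f)\geqslant q$.
\end{proof}

\section{Stabilisation with $K3$ surfaces}\label{sec:main}

Let us return to a monopole datum $(V,W,\mu)$ for $\Gamma$. Let $r$ be
the number of orbit types in a large multiple of $V\oplus W$, let
$c=\dim V+\dim W$, and put
\[
  \varepsilon(n)=r\,h(cn)-1.
\]
By Theorem~\ref{thm:HS}, we have $\varepsilon(n)=o(n)$.
Proposition~\ref{prop:twistor} is the hypothesis of
Theorem~\ref{thm:criterion} for $f=\mu$, and the main result follows.

\begin{theorem}\label{thm:main}
  For every monopole datum, the power $\mu^n$ is stably divisible by
  $\e(W)^m$ whenever $0\leqslant m\leqslant n-\varepsilon(n)$.
\end{theorem}

In particular, any stable class which is killed by $m$ factors $\e(W)$
is killed by $m+o(m)$ factors $\mu$. On the level of invariants, adding
$K3$ surfaces destroys information asymptotically at least as fast as
adding copies of $S^2\!\times\!S^2$.

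Following~\cite{Szymik}, write $[M,N]^\Gamma_f$ for the colimit which
results from repeated multiplication with a map $f$.

\begin{corollary}\label{cor:localisation}
  For all $\Gamma$-spectra $M$ and $N$, multiplication with powers of
  $\e(V)$ induces an isomorphism
  \[
    [M,N]^\Gamma_\mu\cong[M,N]^\Gamma_{\e(W)}.
  \]
\end{corollary}

\begin{proof}
  The groups $[M\wedge S^{pV},N\wedge S^{qW}]^\Gamma$, for integers $p$
  and $q$, form a bigraded module over the ring of the groups
  $[S^{pV},S^{qW}]^\Gamma$. This ring is commutative up to units.
  By~\eqref{eq:relation} and Theorem~\ref{thm:main}, each of $\mu$ and
  $\e(W)$ divides a power of the other. The two localisations of the
  module therefore agree, and $\e(V)$ acts invertibly on them.
\end{proof}

Here is the consequence for Furuta's method.

\begin{theorem}\label{thm:FM}
  For every monopole datum and every $k\geqslant1$, there is a
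  Furuta--Mahowald class of level $(k,b)$ as soon as
  \[
    b\geqslant2k+\varepsilon(k).
  \]
\end{theorem}

\begin{proof}
  If $b\geqslant3k$, take $\e(W)^{b-3k}\mu^k$. Otherwise,
  Theorem~\ref{thm:main} applies to $m=3k-b$, and it gives a stable map
  $\beta\colon S^{kV}\to S^{bW}$ with $\mu^k=\e(W)^m\beta$.
  By~\eqref{eq:relation},
  \[
    \e(W)^m\bigl(\beta\,\e(V)^k-\e(W)^b\bigr)=0.
  \]
  It remains to see that multiplication with $\e(W)^m$ is injective on
  $[S^0,S^{bW}]^\Gamma$. Its kernel is the image of $[S^0,Z]^\Gamma$,
  where $Z=S(mW)_+\wedge S^{bW}$. All fixed point sets of $Z$ are
  connected: $Z^H$ is a point if $W^H=0$, and a suspension otherwise,
  since $b\geqslant1$. Thus, for every representation $R$, the space
  $(S^R\wedge Z)^H$ is $(\dim R^H)$-connected. By obstruction theory,
  every $\Gamma$-map $S^R\to S^R\wedge Z$ is null. Hence
  $[S^0,Z]^\Gamma=0$.
\end{proof}

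For no monopole datum, then, does the existence of a Furuta--Mahowald
class imply an inequality $b\geqslant\lambda k-C$ with $\lambda>2$. In
terms of $b_2(X)=16k+2b$, the constant $10/8$ cannot be raised in this
way.

\section{Examples}

\subsection{The classical equations}

For $\PP=\mathrm{Pin}(2)$, use the universe generated by $\RR$, $D$,
and $\HH$. Theorem~\ref{thm:FM} then recovers the leading term of the
existence results in~\cite{Stolz} and~\cite{HLSX}, which are of course
much more precise in this case. Furuta's inequality shows that the rate
in Theorem~\ref{thm:main} cannot be improved.

Corollary~\ref{cor:localisation} is the converse to the last theorem
of~\cite{Szymik}: the $S^2\!\times\!S^2$-stable invariant determines
the $K3$-stable one. In fact, neither of them sees the smooth
structure.

\begin{proposition}
  For a closed simply-connected spin 4-manifold $X$, the degree on
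  $\PP$-fixed points is an isomorphism
  \[
    [S^{k\HH},S^{bD}]^\PP_\eta\cong\ZZ,
  \]
  and it sends the $K3$-stable Bauer--Furuta invariant of $X$ to $1$.
\end{proposition}

\begin{proof}
  By Corollary~\ref{cor:localisation} and its proof, multiplication
  with powers of $\e(\HH)$ identifies the group with the colimit of the
  groups $[S^0,S^{qD}]^\PP$. It does not change the degree on fixed
  points. For $q\geqslant1$, that degree is an isomorphism from
  $[S^0,S^{qD}]^\PP$ onto $\ZZ$, see Proposition~8.1 in~\cite{Szymik}.
  The monopole map is the identity of $S^0$ on $\PP$-fixed points.
\end{proof}

\subsection{The gauge group $\Sp(1)$}

Let $\Gamma=\Sp(1)\times\mathrm{O}(2)$, with gauge group $\Sp(1)$ and
$V=\RR^2\otimes\HH$. This is the datum of the $\mathrm{PU}(2)$-monopole
equations~\cite{FeehanLeness}. The value of the moment map at
$(v_1,v_2)$ is the endomorphism
\[
  \xi\longmapsto\bar v_1\xi v_1+\bar v_2\xi v_2
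\]
of $\ImH$. Each summand is a non-negative multiple of a rotation of
3-space, so a comparison of determinants shows that the sum vanishes
only at the origin. As $\dim V=8$ and $\dim W=3$, general position only
produces Furuta--Mahowald classes from about $b=8k/3$ onwards.

\begin{proposition}
  For this datum, the least $b$ for which there is a Furuta--Mahowald
  class of level $(k,b)$ is $2k+o(k)$.
\end{proposition}

\begin{proof}
  The upper bound is Theorem~\ref{thm:FM}. For the lower bound, let $H$
  be the circle of pairs consisting of $e^{i\theta}$ and the rotation
  by $\theta$. Then $V^H=\{(v,iv)\}$ and $W^H=\RR i$. The elements
  $(e^{i\theta},1)$ and $(j,\mathrm{diag}(1,-1))$ generate a copy of
  $\PP$ which normalises $H$, and which acts on $V^H$ as on $\HH$ and
  on $W^H$ as on $D$. Passage to $H$-fixed points therefore turns a
  Furuta--Mahowald class into a classical one of the same level, and
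  $b\geqslant2k+1$ by~\cite{Furuta}.
\end{proof}

\subsection{Quivers}

Let $G=\U(a)^l$, and let $V$ be the quaternionification of the sum of
the $l-1$ representations $\mathrm{Hom}(\CC^a,\CC^a)$ which join
consecutive factors. The zeros of the moment map modulo $G$ form an
unframed quiver variety of Dynkin type, and this is a
point~\cite{Nakajima}. So we have a monopole datum, for $G$ and for
every compact group $\Gamma$ which contains $G$ as a normal subgroup
and to which the representation extends. Here
\[
  \frac{\dim V}{\dim W}=\frac{4(l-1)}{l},
\]
which exceeds $3$ for $l\geqslant5$. For large $k$, general position
gives no class at all below the $11/8$-line, and these data might look
like candidates for a proof of the conjecture. By
Theorem~\ref{thm:FM}, each of them has classes all the way down to
$b=2k+o(k)$.

\end{document}
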